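\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\DeclareMathOperator{\poly}{poly}
\newcommand\Oh{\mathcal{O}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal tracking of distinct elements \\ against an adaptive adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A streaming algorithm is \emph{adversarially robust} if it stays correct when every item is chosen after seeing all of its previous answers. We determine the space needed to track robustly, within a factor $1\pm\eps$ and with failure probability $\delta$, the number of distinct elements in a stream over $\{1,\ldots,n\}$. Our algorithm uses $\Oh(\frac{\log\log n+\log\delta^{-1}}{\eps^2}+\log n)$ bits, which B\l asiok showed to be the optimal bound for streams fixed in advance. The adversary is computationally unbounded, the stream may have any length, and there is no random oracle. The best previous bound, due to Woodruff and Zhou, was $\tilde\Oh(\frac1{\eps^2}+\frac{\log n}{\eps})$.

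The algorithm keeps drawing random bits as the stream goes on, and we prove that this is necessary. For algorithms that draw all their randomness at the start and handle streams of any length, robust tracking with constant probability takes $\Theta(\frac{\log\log n}{\eps^2}+\frac{\log^2 n}{\eps})$ bits. For constant $\eps$ this is the square of the non-adaptive bound.
\end{abstract}

\section{Introduction}

In the distinct elements problem we read a sequence of items from $\{1,\ldots,n\}$ and must approximate, using little memory, the number $F_0$ of different items in it. The problem goes back to Flajolet and Martin \cite{FM83}, and for a stream that is fixed in advance its complexity is known. Kane, Nelson and Woodruff \cite{KNW10} obtained a $(1\pm\eps)$-approximation with constant probability in $\Oh(\eps^{-2}+\log n)$ bits. B\l asiok \cite{Bla18} found the right dependence on the failure probability $\delta$. He also solved the \emph{strong tracking} problem, in which the answer must be correct after every update, using
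\begin{equation}\label{eq:bound}
\Oh\left(\frac{\log\log n+\log\delta^{-1}}{\eps^2}+\log n\right)
\end{equation}
bits. Each of the three terms is necessary \cite{Bla18,JW13,AMS96}.

\paragraph{Adaptive adversaries.}
One usually tracks a statistic in order to act on it, and then later items depend on earlier answers. The analyses above say nothing about this situation. They rely on hash functions with short descriptions, the answers reveal information about those descriptions, and the rest of the stream need not be independent of them.

Ben-Eliezer, Jayaram, Woodruff and Yogev \cite{BJWY22} formalized this as a game against an adaptive adversary. For constant $\delta$ they gave a robust algorithm for distinct elements with $\tilde\Oh(\eps^{-3}+\eps^{-1}\log n)$ bits, where $\tilde\Oh$ hides powers of $\log\eps^{-1}$ and $\log\log n$. They also came close to \eqref{eq:bound} in two easier settings: with a random oracle, and with a cryptographic assumption and a time-bounded adversary. Hassidim et al.\ \cite{HKMMS20} lowered the exponent of $\eps^{-1}$ to $2.5$ using differential privacy, at the price of more factors of $\log n$. Woodruff and Zhou \cite{WZ21} reached $\tilde\Oh(\eps^{-2}+\eps^{-1}\log n)$ using difference estimators, and this is the best unconditional bound that we know of. Robust algorithms with $\poly(\eps^{-1},\log n)$ bits now exist even with deletions \cite{GLWYZ26}; see \cite{WZ26} for a survey.

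The term $\eps^{-1}\log n$ has a natural source. While $F_0$ doubles, the answer must change about $\eps^{-1}$ times, and the moment of each change can reveal about $\log n$ bits about the hash function. A revealed function cannot be replaced on the spot, since a new one has not seen the past items. The algorithms of \cite{BJWY22,WZ21} therefore keep about $\eps^{-1}$ independent sketches in reserve.

\paragraph{Our contribution.}
We show that no such reserve is needed. We give a robust algorithm with space \eqref{eq:bound}, for all $n$, $\eps$ and $\delta$ and for streams of any length. Adaptivity therefore costs only a constant factor, and the oracle and the cryptographic assumption of \cite{BJWY22} can both be removed. For example, at $\eps=1/\sqrt{\log n}$ the space drops from more than $\log^{3/2}n$ to $\Oh(\log n\log\log n)$. An analogous upper bound follows for the frequency moments $F_p$ with $0<p<1$.

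Like the earlier robust algorithms, ours draws fresh random bits during the stream. The classical algorithms choose their hash functions once and are deterministic afterwards. We call such algorithms \emph{seeded}, and we prove that a robust seeded algorithm needs $\Omega(\eps^{-1}\log^2n)$ bits. The bound assumes nothing about how the algorithm works, and for constant $\delta$ it determines the complexity in this model as well. To our knowledge it is the first separation between adaptive and non-adaptive streams for counting distinct elements without deletions. Attacks on cardinality sketches such as \cite{AC24} query arbitrary sets, which an adversary that only inserts cannot do.

There are two limitations. Our update time is polynomial in the space bound, and hence in $\eps^{-1}$. The attack behind the lower bound uses very long streams in general, although $n$ updates suffice against algorithms that ignore repeated items.

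\section{Notation}

We write $[m]=\{1,\ldots,m\}$, and $\log$ has base $2$. We assume $n\ge4$ and $\eps,\delta\le1/2$. A hash family is \emph{pairwise independent} if its values at any two points are uniform and independent. When $R$ is a power of two, such a function $[N]\to[R]$ is described by $\Oh(\log NR)$ bits.

In each step of the \emph{game}, the adversary inserts an item of $[n]$ and the algorithm publishes a number. The adversary knows the code of the algorithm and all published numbers, but does not see its memory or its random bits. It has unlimited computing power, and the number of steps is finite but arbitrary. An algorithm is \emph{$(\eps,\delta)$-robust} if, against every adversary, with probability at least $1-\delta$ every published number lies between $(1-\eps)F_0$ and $(1+\eps)F_0$, where $F_0$ is the current number of distinct items. By averaging, it is enough to consider deterministic adversaries.

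Random bits that the algorithm wants to read again count towards its space. A \emph{seeded} algorithm with $S$ bits is a deterministic automaton with at most $2^S$ states, started in a random state, whose answer is a function of its state.

\section{Overview of our approach}

\subsection{Robust tracking in optimal space}

In Section~\ref{sec:main} we prove the main theorem.

\begin{theorem}\label{thm:main}
There is an $(\eps,\delta)$-robust algorithm for distinct elements that uses
\[
\Oh\left(\frac{\log\log n+\log\delta^{-1}}{\eps^2}+\log n\right)
\]
bits in the worst case. Its update time is polynomial in this bound.
\end{theorem}

With a random oracle, adaptivity does not help against a sketch that ignores duplicates. An old item changes nothing, and a new item has a fresh hash value whichever item it is. This observation is from \cite{BJWY22}. We want the same conclusion for a hash function with a short description. The proof has two parts: a \emph{clock}, which limits what the adversary learns, and a pseudorandom construction, which makes this limited knowledge harmless.

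A reduction of Cohen \cite{Coh17} carries the result over to the moments $F_p=\sum_xf_x^p$, where $f_x$ is the number of occurrences of $x$.

\begin{corollary}\label{cor:fp}
For every constant $p\in(0,1)$, the moment $F_p$ of a stream of length at most $m$ can be tracked $(\eps,\delta)$-robustly with $\Oh(\eps^{-2}(\log\log (nm)+\log\delta^{-1})+\log(nm))$ bits.
\end{corollary}

\subsection{The clock}

As in \cite{BJWY22}, we round the published value so that it changes rarely, and we start new sketches when the items already seen are a negligible part of what those sketches will have to count. The period between two changes is a \emph{round}. The adversary learns nothing during a round except when it ends. The trouble is that it may end at any update.

At the start of each round we therefore create a small auxiliary sketch with a fresh seed. It counts the distinct items inserted \emph{during this round}, and it ticks at least once for every $\eps F_0$ of them. The main sketches are consulted only at ticks. Old items can make the clock tick too, but each of them counts only once, so a round has $\poly(\eps^{-1})$ ticks however long it lasts.

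The end of the round may reveal a great deal about the seed of the clock. This does no harm, because the clock needs no history and is thrown away at that moment. About the main sketches the adversary learns only the index of a tick, which is $\Oh(\log\eps^{-1})$ bits. The clock is constructed in Section~\ref{sec:clock}.

\subsection{Pseudorandom construction}

A main sketch still reveals $\tilde\Oh(\eps^{-1})$ bits during its life. A union bound over all transcripts would require failure probability $2^{-\tilde\Oh(1/\eps)}$ at accuracy $\eps$, which costs $\eps^{-3}$ bits. We charge the union bound to the error of a pseudorandom generator instead. This increases only the length of the seed, and only by $\tilde\Oh(\eps^{-1})$ bits per sketch.

More precisely, we compare the game with a model game. There, almost every sketch behaves as a random function of the true number of distinct items, and the few others answer blindly. The adversary has no leverage in the model game. In Section~\ref{sec:prg} we show that each transcript is at most $2^r$ times as likely in the real game as in the model game, where $r$ is the number of sketches that vote on each decision. A majority vote fails in the model game with probability $2^{-3r}$, which absorbs this factor. The construction uses only pairwise independence, the generator of \cite{INW94}, and one walk on an expander. In particular it needs none of the samplers for unbounded functions that appear in \cite{Bla18}.

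\subsection{Lower bound for seeded algorithms}

In Section~\ref{sec:lower} we prove the following theorem.

\begin{theorem}\label{thm:lower}
For $n^{-1/4}\le\eps\le1/2$, every $(\eps,\frac13)$-robust seeded algorithm for distinct elements uses $\Omega(\eps^{-1}\log^2n)$ bits.
\end{theorem}

Together with the tracking lower bound of \cite{Bla18} and a count of the random bits in Theorem~\ref{thm:main}, this gives a tight bound.

\begin{corollary}\label{cor:seeded}
There is a constant $c>0$ such that for $n^{-c}\le\eps\le c$, the space complexity of $(\eps,\frac13)$-robust seeded algorithms is $\Theta(\eps^{-2}\log\log n+\eps^{-1}\log^2n)$.
\end{corollary}

The adversary hides each new item in a large batch of old ones. By the hardness of set disjointness, a typical batch is unlikely to change the answer. The adversary computes this probability under its current beliefs about the seed, and skips the few batches for which it is not tiny. Every change of the answer is then a surprise that reveals $\Omega(\log n)$ bits of the seed, and a correct answer must change $\Omega(\eps^{-1}\log n)$ times. Adversaries that learn the initial state, and the distinction between fresh and initial randomness, come from work of Stoeckl \cite{Sto23} and of Chakrabarti and Stoeckl \cite{CS24} on finding a missing item.

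\section{Robust tracking of distinct elements}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:clock} and Lemma~\ref{lem:dom} below. We make no attempt to optimize constants.

If $\eps^{-2}\ge n$ we store the set as a bit vector, so assume otherwise. Let $k$ be the smallest power of $4$ with $k\ge2^{26}/\eps$, and put
\[
\kappa=\log k,\qquad r=\lceil C(\log\log n+\log\delta^{-1})\rceil,\qquad K=4k^2,\qquad D=k^3,
\]
where $C$ is a sufficiently large absolute constant. Our target is $\Oh(rk^2+\log n)$ bits.

We replace each item by $k^2$ distinct copies, and let the adversary play in the larger universe $[N]$, where $N=k^2n$. This only makes it stronger. Let $F$ be the number of distinct items in the new stream. We maintain a public value $V$, initially $k^2$, and we will show that with probability $1-\delta$,
\begin{equation}\label{eq:goal}
|V-F|\le205\,V/k\qquad\text{whenever }F\ge k^2.
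\end{equation}
Since $205/k\le\eps/2$, the number $V/k^2$ is then a correct answer to the original problem. Before the first item we answer $0$.

\emph{Phase $j$} is the time during which $2^j\le V<2^{j+1}$. In this phase $V$ grows in steps of $\Delta=2^j/k$, and a \emph{round} is the time spent at one value of $V$. So a phase has $k$ rounds. \emph{Epoch $e$} consists of the phases $j$ with $e\kappa\le j<(e+1)\kappa$. We start in phase $2\kappa$ and epoch $2$. If $V$ ever reaches $4N$ the algorithm gives up, so there are $\Oh(\log n)$ phases.

\subsection{The algorithm}

The first ingredient is the clock. An update is a \emph{first occurrence} for a clock if the clock has not seen that item before.

\begin{lemma}\label{lem:clock}
For every phase $j$ there is a streaming algorithm, with $\Oh(\log n+r\log k)$ random bits and $\Oh(rk^2+\log n)$ bits of space, that marks at most $2k^2$ updates as \emph{ticks} and has the following property. On every fixed stream with at most $4\cdot2^j$ distinct items, except with probability $8k^{1-r/8}$, there is a tick among any $\Delta-1$ consecutive first occurrences.
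\end{lemma}

The second ingredient is a bitmap in the style of \cite{FM83,KNW10}. For a phase $j$, let
\[
R_j=D2^j,\qquad \varphi_j(a)=1-(1-a/R_j)^D .
\]
Since $D$ is large, $\varphi_j'(a)=2^{-j}(1-a/R_j)^{D-1}$ satisfies
\begin{equation}\label{eq:slope}
2^{-j}/100\le\varphi_j'(a)\le2^{-j}\qquad\text{for }0\le a\le4\cdot2^j .
\end{equation}

\begin{definition}[Counter]
A \emph{counter for phase $j$} has $K$ bins. Bin $b$ has $D$ functions $h_{b,1},\ldots,h_{b,D}\colon[N]\to[R_j]$ from a pairwise independent family. It becomes \emph{occupied} when the counter sees an item $x$ with $h_{b,d}(x)=1$ for some $d$.

If during a phase $i<j$ the number of occupied bins exceeds $2^{14}\,2^{-(j-i)/2}K$, the counter is \emph{erased}. When it is polled in phase $j$, the counter votes \emph{yes} if it has been erased or has at least $\theta(V)$ occupied bins, and \emph{no} otherwise. Here $\theta(V)$ is a fixed integer within distance $1$ of $K\varphi_j(V)$.
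\end{definition}

\emph{Bank $e$} consists of $r$ counters for each phase of epoch $e$. All their hash functions are generated from one seed, as described in Lemma~\ref{lem:dom}. Bank $e$ is created with a fresh seed when epoch $e-1$ begins, except that bank $2$ is created at the start. A counter is discarded when its phase ends, and the seed of a bank when its epoch ends. Each round has its own clock with a fresh seed.

An update is processed as follows.
\begin{enumerate}
\item Give the item to the clock and to all existing counters.
\item If the clock ticks, poll the $r$ counters of the current phase.
\item If more than $r/2$ of them vote yes, increase $V$ by $\Delta$ and begin a new round.
\end{enumerate}

\subsection{The model game}

For the analysis, we \emph{stop} the game just before any update that would make $F>4\cdot2^j$, where $j$ is the current phase. We will see that this is unlikely to happen. We compare the counters with two imaginary kinds.

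\begin{definition}[Ideal, blind and model counters]
An \emph{ideal} counter for phase $j$ draws independent uniform numbers $U_{b,d}\in[R_j]$ for $b\in[K]$ and $d\in[D]$. After it has seen exactly $a$ distinct items, bin $b$ is occupied if and only if $\min_dU_{b,d}\le a$. It is erased and votes by the same rules as a real counter.

A \emph{blind} counter draws, for each round of its phase, an independent uniform $u\in[2k^2+1]$. It votes no before the $u$-th tick of that round, and yes from then on.

Put $Z=e^{64/k}+1/k$. A \emph{model} counter is blind with probability $1/(kZ)$ and ideal otherwise.
\end{definition}

Fix an epoch $e$, a deterministic adversary, the seeds of the clocks of all rounds, and the seeds of all banks other than bank $e$. The stopped game, up to the end of epoch $e$, is then determined by the list of votes cast by the counters of bank $e$. We call this list the \emph{transcript}. In the \emph{model game}, the counters of bank $e$ are replaced by independent model counters.

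\begin{lemma}\label{lem:dom}
The hash functions of a bank can be generated from a seed of $\Oh(\log n+rk\log^2k)$ bits so that, however the data above are fixed, every transcript $\tau$ satisfies
\[
\Pr_{\mathrm{real}}(\tau)\le2^r\Pr_{\mathrm{model}}(\tau).
\]
Each hash function can be recovered from the seed in linear space and polynomial time.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

Call a poll \emph{wrong} if it increases $V$ although $F<V-200\Delta$, or leaves $V$ unchanged although $F>V+204\Delta$.

\begin{lemma}\label{lem:polls}
In the stopped game, the probability of a wrong poll in epoch $e$ is at most $\kappa2^{-2r}$.
\end{lemma}

\begin{proof}
Fix the data as above. The transcript determines whether there is a wrong poll in epoch $e$. By Lemma~\ref{lem:dom}, it is enough to bound the probability of this event in the model game by $\kappa2^{-3r}$.

For an ideal counter for phase $j$, let $X(a)$ be the number of bins $b$ with $\min_dU_{b,d}\le a$. Call a model counter \emph{good} if it is ideal and
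\begin{enumerate}
\item[(i)] $|X(a)/K-\varphi_j(a)|\le1/k$ for all integers $0\le a\le R_j$;
\item[(ii)] $X(4\cdot2^i)\le2^{14}\,2^{-(j-i)/2}K$ for all $0\le i<j$.
\end{enumerate}
This is a property of the numbers $U_{b,d}$ alone, and does not involve the stream.

The function $X/K$ is the empirical distribution function of $K$ independent samples with distribution function $\varphi_j$. By the Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas90}, (i) fails with probability at most $2e^{-2K/k^2}=2e^{-8}<2^{-10}$. By \eqref{eq:slope} we have $\E X(4\cdot2^i)\le4K2^{-(j-i)}$, so by Markov's inequality (ii) fails with probability at most $2^{-12}\sum_{d\ge1}2^{-d/2}<2^{-10}$. A counter is blind with probability at most $1/k$. Hence it is good except with probability $2^{-8}$. The probability that at least half of the $r$ counters for phase $j$ are not good is at most $2^r(2^{-8})^{r/2}=2^{-3r}$.

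It remains to show that no poll in phase $j$ is wrong when more than half of these counters are good. In the stopped game $F\le4\cdot2^i$ throughout each phase $i$, so by (ii) a good counter is never erased. At a poll, let $a$ be the number of distinct items that the bank has seen. When the bank was created there were at most $4\cdot2^{(e-1)\kappa}\le4\Delta$ distinct items, so
\[
F-4\Delta\le a\le F\le4\cdot2^j .
\]
If a good counter votes yes, then $\varphi_j(a)\ge\varphi_j(V)-2/k$ by (i). By \eqref{eq:slope} this gives $F\ge a\ge V-200\Delta$. If it votes no, then likewise $a\le V+200\Delta$, and $F\le V+204\Delta$. Whichever way the poll goes, some good counter voted that way, so the poll is not wrong.
\end{proof}

\paragraph{Correctness.}
Consider a round, and condition on everything before it. The value $V$ is constant during the round. So the items of the round form a prefix of the sequence that the adversary would play if $V$ never changed again, cut off by the stopping rule. This sequence is independent of the seed of the new clock, and Lemma~\ref{lem:clock} applies to it.

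There are $\Oh(k\log n)$ rounds, so some clock fails with probability $\Oh(k^{2-r/8}\log n)\le\delta/2$. There are $\Oh(\log n)$ phases, so by Lemma~\ref{lem:polls} some poll is wrong with probability $\Oh(2^{-2r}\log n)\le\delta/2$. Assume that neither happens.

Every round begins at a tick or at the start of the stream, and an item that increases $F$ is a first occurrence for the current clock. Hence $F$ grows by less than $\Delta$ from one tick up to and including the next.

We claim that $F\le V+204\Delta$ at the start and right after every poll. If the poll leaves $V$ unchanged, this holds because the poll is not wrong. If it increases $V$, it holds by induction: $V$ has grown by $\Delta$, the count $F$ has grown by less since the previous poll, and $\Delta$ never decreases. Therefore at all times
\[
F\le V+205\Delta\le3\cdot2^j .
\]
In particular the game is never stopped. In the other direction, $F\ge V-201\Delta$ right after every increase of $V$, and this stays true until the next one. Before the first increase we have $V=k^2$. Since $\Delta\le V/k$, these bounds prove \eqref{eq:goal}. They also show that $V$ stays below $4N$.

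\paragraph{Space.}
At any time we store $V$, one clock and at most two banks. The two seeds take $\Oh(\log n+rk\log^2k)$ bits. A subset of $[K]$ with at most $\rho K$ elements, where $\rho\le1$, can be stored in $\Oh(K\sqrt\rho+\log K)$ bits by writing down the gaps between its elements. In phase $i$ there are $r$ counters for each of at most $2\kappa$ phases $j\ge i$. By the erasure rule they take
\[
r\sum_{0\le d<2\kappa}\Oh\left(K2^{-d/4}+\log K\right)=\Oh(rk^2)
\]
bits in total. The threshold $\theta(V)$ can be computed by repeated squaring with $\Oh(\log k)$ bits of precision. An update evaluates $\Oh(r\kappa KD)$ hash functions one after another. This takes $\Oh(rk^2+\log n)$ bits of working memory and time polynomial in that bound. \qed

\subsection{Frequency moments}

\begin{proof}[Proof of Corollary~\ref{cor:fp}]
We may assume that $\eps^{-1}$ and $\log\delta^{-1}$ are at most $nm$, as otherwise we can store all frequencies. Let $Q=\lceil C'\eps^{-2}\log(nm/\delta)\rceil$ for a large constant $C'$. When $x$ arrives, then for each $i\in[M]$ independently, with probability $1-\exp(-(Q/i)^{1/p})$, we give the pair $(x,i)$ to the algorithm of Theorem~\ref{thm:main}. We run that algorithm with parameters $\eps/3$ and $\delta/2$.

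For the analysis, draw in advance the coins for every occurrence of every item. After $f\le m$ occurrences of $x$, the number of distinct pairs $(x,i)$ is a sum of independent indicators with mean
\[
\sum_{i\le M}\left(1-e^{-f(Q/i)^{1/p}}\right)=\Gamma(1-p)\,Qf^p\pm2 .
\]
Here we compared the sum with $\int_0^\infty(1-e^{-f(Q/y)^{1/p}})\,dy$, and chose $M=(mQ)^{\Oh_p(1)}$ so that the omitted terms add up to at most $1$. By the Chernoff bound and a union bound over all $x$ and $f$, with probability $1-\delta/2$ all these numbers are within a factor $1\pm\eps/3$ of $\Gamma(1-p)Qf^p$. This event does not depend on the adversary, and on it the number of distinct pairs is always $(1\pm\eps/3)\Gamma(1-p)QF_p$. Finally, the adversary together with the reduction is an adversary for Theorem~\ref{thm:main}, on a universe of size $nM=(nm)^{\Oh_p(1)}$.
\end{proof}

\section{The clock}\label{sec:clock}

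We use the following standard objects. For every $\lambda>0$ and even $s$ there is a regular graph on $\{0,1\}^s$ of degree $\poly(1/\lambda)$ whose nontrivial normalized eigenvalues are at most $\lambda$ in absolute value, and whose neighbours can be computed in linear space and polynomial time. One can take a power of the graph of \cite{GG81}; see \cite[Chapter 4]{Vad12}. We call it a \emph{$\lambda$-expander}. A walk with $t$ vertices is described by $s+\Oh(t\log\lambda^{-1})$ bits. The next lemma is well known, and we include its proof in the appendix.

\begin{lemma}\label{lem:walk}
Let $v_1,\ldots,v_t$ be a random walk on a $\lambda$-expander, with $v_1$ uniform. For any vertex sets $B_1,\ldots,B_t$ of densities $\mu_1,\ldots,\mu_t$,
\[
\Pr(v_i\in B_i\text{ for all }i)\le\prod_{i=1}^t\bigl((1-\lambda)\mu_i+\lambda\bigr).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:clock}]
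Let $R=\sqrt k\,2^j$. This is a power of two, and $R\ge k^2$ because $j\ge2\kappa$. Choose $r$ pairwise independent functions $[N]\to[R]$, whose seeds are the vertices of a random walk on a $k^{-1/2}$-expander. For each function $h$ keep a bitmap of length $k^2$, in which an item $x$ sets bit $h(x)$ if $h(x)\le k^2$. Let $W$ be the total number of set bits. The clock ticks whenever $\lfloor2W/r\rfloor$ increases. Since $W\le rk^2$, it ticks at most $2k^2$ times. The bounds on space and randomness are immediate.

Split the first occurrences, in order, into blocks of size $g=\Delta/2$. There are at most $8k$ complete blocks, and any $2g-1$ consecutive first occurrences contain one. So it is enough to show that a fixed block $G$ contains a tick except with probability $k^{-r/8}$.

For a single random $h$, let $Y$ be the number of $x\in G$ with $h(x)\le k^2$. Let $Y'$ be the number of pairs $(x,y)$ such that $x\in G$, the item $y$ is in an earlier block, and $h(x)=h(y)\le k^2$. By pairwise independence,
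\[
\E Y=\frac{gk^2}{R}=\frac{\sqrt k}2,\qquad \operatorname{Var}Y\le\frac{\sqrt k}2,\qquad \E Y'\le g\cdot4\cdot2^j\cdot\frac{k^2}{R^2}=2 .
\]
If $G$ sets no new bit in the bitmap of $h$, then $Y\le Y'$, so $Y\le\sqrt k/4$ or $Y'>\sqrt k/4$. By the inequalities of Chebyshev and Markov, this has probability at most $16/\sqrt k$.

By Lemma~\ref{lem:walk} and a union bound over subsets of $[r]$, the probability that $G$ sets no new bit in at least half of the bitmaps is at most $2^r(17/\sqrt k)^{r/2}\le k^{-r/8}$. Here we used $k\ge68^4$. In the remaining case $W$ grows by more than $r/2$ during $G$, and the clock ticks.
\end{proof}

\section{Lower bound for seeded algorithms}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Fix an $(\eps,\frac13)$-robust seeded algorithm with $S$ bits, and let $n$ be large. We may assume $S\le\sqrt n$, since $\eps^{-1}\log^2n=o(\sqrt n)$.

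We first modify the algorithm so that it publishes the largest answer it has given so far. As $F_0$ never decreases, the modified algorithm is still robust. It has at most $2^{2S}$ states, of which at most $2^S$ are initial, and its answer never decreases.

Put $B=\lceil n^{3/4}\rceil$, $J=\lceil n^{7/8}\rceil$ and $\eta=n^{-1/16}$. Let $P$ be a uniformly random subset of $[n]$ of size $3B$. An \emph{idle batch} is a uniformly random $B$-element subset of $P$. A \emph{live batch} is a uniformly random $(B-1)$-element subset of $P$ together with a uniformly random item outside $P$. Different batches are independent given $P$, and the items of a batch are inserted in increasing order.

Start the algorithm in any state and feed it idle batches forever. Its answer is nondecreasing and takes finitely many values, so it changes only finitely many times. There are finitely many states and finitely many sets $P$. Hence there is a number $M$ such that, for every state and every $P$,
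\begin{equation}\label{eq:settle}
\Pr(\text{the answer changes after the first $M$ idle batches})\le n^{-2}.
\end{equation}
A \emph{live block} is a live batch followed by $M$ idle batches. An \emph{idle block} is a sequence of $M+1$ idle batches.

\subsection{A new item is rarely noticed}

We use the following form of the lower bound for set disjointness.

\begin{theorem}[\cite{Raz92}]\label{thm:disj}
Alice and Bob hold $B$-element sets $X,Y\subseteq[4B]$ with $|X\cap Y|\le1$. Every public-coin protocol that decides whether $X\cap Y=\emptyset$, with error at most $1/3$, uses $\Omega(B)$ bits of communication.
\end{theorem}

\begin{lemma}\label{lem:notice}
Let $s$ be a random state, with any joint distribution with $P$, and draw a block independently of $s$ given $P$. Let $p_{\mathrm{live}}$ and $p_{\mathrm{idle}}$ be the probabilities that a live block and an idle block, respectively, change the answer when started from $s$. Then $p_{\mathrm{live}}\le p_{\mathrm{idle}}+\Oh(n^{-1/8})$.
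\end{lemma}

\begin{proof}
Suppose that $\alpha=p_{\mathrm{live}}-p_{\mathrm{idle}}>0$. Given $X$ and $Y$, the players draw a public random injection $\pi\colon[4B]\to[n]$. Bob sets $P=\pi([4B]\setminus Y)$, samples $s$ from its conditional distribution given $P$, and sends $s$ to Alice. She runs the algorithm on the batch $\pi(X)$ and returns the resulting state. Bob runs $M$ idle batches, and accepts if the final answer differs from the answer in state $s$.

The set $P$ is uniform. Given $P$, the batch $\pi(X)$ is distributed as an idle batch if $X\cap Y=\emptyset$, and as a live batch if $|X\cap Y|=1$. So Bob accepts with probability exactly $p_{\mathrm{idle}}$ in the first case and $p_{\mathrm{live}}$ in the second. With $\Oh(\alpha^{-2})$ independent repetitions the players solve disjointness using $\Oh(S/\alpha^2)$ bits. By Theorem~\ref{thm:disj}, $\alpha=\Oh(\sqrt{S/B})=\Oh(n^{-1/8})$.
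\end{proof}

\subsection{The attack}

The adversary draws $P$, a block $\sigma_0$ consisting of all of $P$ followed by $M$ idle batches, and live blocks $\sigma_1,\ldots,\sigma_J$. It inserts $\sigma_0$.

Throughout, it maintains the set $\mathcal C$ of initial states that are consistent with the answers seen so far. Given the adversary's coins and these answers, the initial state has its original distribution conditioned on $\mathcal C$. For $t=1,\ldots,J$, the adversary computes the probability $q_t$, under this conditional distribution, that inserting $\sigma_t$ now would change the answer. If $q_t\le\eta$ it inserts $\sigma_t$. Otherwise it \emph{skips} $\sigma_t$.

\begin{lemma}\label{lem:skip}
With probability $1-o(1)$, the final number of distinct items is at least $J/2$.
\end{lemma}

\begin{proof}
Let $s_t$ be the state of the algorithm before step $t$. Given $P$, the block $\sigma_t$ is independent of $s_t$. So $\E q_t$ is the quantity $p_{\mathrm{live}}$ of Lemma~\ref{lem:notice} for the state $s_t$.

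We bound the corresponding $p_{\mathrm{idle}}$. Let $s_0$ be the initial state. For $0\le i<t$, let $A_i$ be the following event: if we start in $s_i$, insert $\sigma_i$, and then insert a fresh idle block, the answer changes during that idle block. This event is defined whether or not $\sigma_i$ is skipped. The block $\sigma_i$ ends with $M$ idle batches that, given $P$, are independent of what precedes them. So $\Pr(A_i)\le n^{-2}$ by \eqref{eq:settle}. The state $s_t$ is the result of the last block that was not skipped, and therefore $p_{\mathrm{idle}}\le\sum_{i<t}\Pr(A_i)\le Jn^{-2}$.

It follows that $\E q_t=\Oh(n^{-1/8})$. By Markov's inequality, $\sigma_t$ is skipped with probability $\Oh(n^{-1/16})$. Each live block contains one uniformly random item outside $P$, and this item appears in an earlier block with probability at most $J/(n-3B)=o(1)$. So the expected number of steps that add no new item is $o(J)$, and the lemma follows from Markov's inequality.
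\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
With probability at least $2/3-o(1)$, all answers are correct and the conclusion of Lemma~\ref{lem:skip} holds. Consider such an execution.

Each inserted live block raises $F_0$ by at most one. So at the ends of blocks, $F_0$ takes every integer value between $3B$ and $J/2$. Correct answers for the values $a$ and $a'$ are different when $a'>(1+4\eps)a$, because $\frac{1+\eps}{1-\eps}\le1+4\eps$. For $a\ge3B$ we have $\eps a\ge1$, so there is such an integer $a'\le(1+5\eps)a$. Hence the answer changes during at least
\[
u=\left\lfloor\frac{\ln(J/(6B))}{5\eps}\right\rfloor=\Omega(\eps^{-1}\log n)
\]
of the inserted live blocks.

The adversary inserts a live block only if $q_t\le\eta$. Each such change therefore multiplies the probability of $\mathcal C$, under the initial distribution, by at most $\eta$. At the end this probability is at most $\eta^u$. The true initial state is in $\mathcal C$, so it is a state of probability at most $\eta^u$. All such states together have probability at most $2^S\eta^u$. We conclude that $2^S\eta^u\ge2/3-o(1)$, and so
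\[
S\ge\frac{u\log n}{16}-1=\Omega(\eps^{-1}\log^2n).\qedhere
\]
\end{proof}

\begin{remark}
The number $M$ depends on the algorithm and may be very large. But the attack inserts at most $3B+J\le n$ distinct items. If the state of the algorithm is never changed by an item that has already occurred, all repetitions can be left out, and the stream has length at most $n$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:seeded}]
The lower bound is Theorem~\ref{thm:lower} together with the bound $\Omega(\eps^{-2}\log\log n)$ of \cite{Bla18}, which holds even for fixed streams.

For the upper bound, we draw all random bits of the algorithm of Section~\ref{sec:main} at the start and store them. There are $\Oh(k\log n)$ clocks with $\Oh(\log n+r\log k)$ random bits each. There are $\Oh(\log n/\log k)$ banks with $\Oh(\log n+rk\log^2k)$ random bits each. The total is
\[
\Oh(k\log^2n+rk\log k\log n),\qquad\text{where now }r=\Oh(\log\log n).
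\]
If $k\le\log^2n$, then $r\log k=\Oh(\log n)$ and the second term is $\Oh(k\log^2n)$. Otherwise $\log k\log n=\Oh(k)$ and it is $\Oh(rk^2)$.
\end{proof}

\section{Pseudorandom construction}\label{sec:prg}

In this section we prove Lemma~\ref{lem:dom}. We use the generator of Impagliazzo, Nisan and Wigderson.

\begin{theorem}[\cite{INW94}]\label{thm:inw}
For all $s,t,w$ and $\gamma>0$ there is a generator that maps $s+\Oh(\log t\cdot\log(wt/\gamma))$ random bits to $t$ strings of $s$ bits, with the following property. For every branching program of width $w$ that reads the strings once and in order, the acceptance probability is within $\gamma$ of its value on independent uniform strings. Each string can be computed in space linear, and time polynomial, in the length of the seed.
\end{theorem}

\paragraph{The construction.}
Put
\[
L=(2k^2+1)^k,\qquad \gamma=\frac1{2kL},\qquad w=(4k+1)(K+1)^{4k}.
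\]
Both $\log\gamma^{-1}$ and $\log w$ are $\Oh(k\log k)$. A counter needs $t=KD$ hash functions, each described by $s=\Oh(\log n)$ bits. We list them bin by bin and generate them by Theorem~\ref{thm:inw}. The \emph{key} of the counter is the seed of this generator, which has $\Oh(\log n+k\log^2k)$ bits.

The keys of the $r\kappa$ counters of a bank are the vertices of a random walk on a $\gamma$-expander. So the seed of the bank has
\[
\Oh(\log n+k\log^2k)+\Oh(r\kappa\cdot k\log k)=\Oh(\log n+rk\log^2k)
\]
bits, and a hash function is recovered by following the walk and then evaluating the generator.

Building a hash function from many pairwise independent pieces, whose seeds come from a generator for small space, is an idea from the work of Armoni, Saks, Wigderson and Zhou on combinatorial rectangles \cite{ASWZ96}. Expander walks over the seeds of distinct element counters are used in \cite{Bla18,Kar23}. What we need beyond this is a comparison that holds for each transcript separately.

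\paragraph{A single counter on a fixed run.}
A transcript $\tau$ determines a \emph{run}: the stream, the ticks, and the boundaries of rounds and phases. We can feed this fixed run to any one counter and record its votes. The first step compares a counter with independent hash functions to an ideal counter. The error is multiplicative, which matters because a transcript may be exponentially unlikely.

\begin{lemma}\label{lem:ideal}
Fix a run and a counter of the bank. Any given sequence of votes is at most $e^{64/k}$ times as likely when the $KD$ hash functions of the counter are independent as it is when the counter is ideal.
\end{lemma}

\begin{proof}
Let $j$ be the phase of the counter, and let $x_1,\ldots,x_a$ be the distinct items that it sees, in order of first appearance. By the stopping rule, $a/R_j\le\beta$ with $\beta=4/D$.

For one pairwise independent function $h$, let $T$ be the least $i$ with $h(x_i)=1$, and let $T=\infty$ if there is none. For a uniform $U\in[R_j]$, let $T'=U$ if $U\le a$, and let $T'=\infty$ otherwise. For $i\le a$,
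\[
\Pr(T=i)\le\Pr(h(x_i)=1)=1/R_j=\Pr(T'=i).
\]
By the Bonferroni inequality, and since $\beta\le1/2$,
\[
\Pr(T=\infty)\le1-\frac a{R_j}+\frac{\beta^2}2\le(1+\beta^2)\left(1-\frac a{R_j}\right)=(1+\beta^2)\Pr(T'=\infty).
\]
The votes of the real counter are a function of $KD$ independent copies of $T$. The votes of the ideal counter are the same function of $KD$ independent copies of $T'$. Finally, $(1+\beta^2)^{KD}\le e^{16K/D}=e^{64/k}$.
\end{proof}

Call a sequence of votes of one counter \emph{monotone} if in no round a yes is followed by a no. The votes of a real counter are always monotone. Indeed, during a round of its own phase the counter is not erased, its threshold is fixed, and its bins only fill up.

\begin{lemma}\label{lem:one}
Fix a run, a counter of the bank, and a monotone sequence $\nu$ of votes. Let $\mu$ be the fraction of keys with which the counter votes $\nu$ on this run. Then
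\[
\mu+\gamma\le Z\cdot\Pr(\text{a model counter votes $\nu$ on this run}).
\]
\end{lemma}

\begin{proof}
We first show that a branching program of width $w$ can read the hash functions of the counter and decide whether it votes $\nu$. Choose as \emph{checkpoints} the following updates:
\begin{itemize}
\item the last update of each phase that precedes the counter's own phase and during which it exists;
\item in each round of its own phase, the last tick at which $\nu$ says no and the first tick at which $\nu$ says yes, where these exist.
\end{itemize}
There are at most $2\kappa+2k\le4k$ checkpoints. Consider the number of occupied bins at each of them, disregarding erasure. The numbers at checkpoints of the first kind determine whether the counter is erased. By monotonicity, the remaining numbers then determine whether its votes equal $\nu$.

The program processes the bins one at a time. It remembers the count so far for each checkpoint, and the earliest checkpoint by which the functions read so far occupy the current bin. This takes at most $(K+1)^{4k}(4k+1)=w$ states. The run is built into the transitions, so its length plays no role.

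By Theorem~\ref{thm:inw} and Lemma~\ref{lem:ideal},
\[
\mu\le e^{64/k}\Pr(\text{an ideal counter votes }\nu)+\gamma .
\]
A phase has at most $k$ rounds, and a round has at most $2k^2$ ticks. As $\nu$ is monotone, a blind counter votes $\nu$ with probability at least $1/L=2k\gamma$. Therefore
\[
\mu+\gamma\le e^{64/k}\Pr(\text{an ideal counter votes }\nu)+\frac1k\Pr(\text{a blind counter votes }\nu).
\]
By the definition of a model counter, the right side is $Z$ times the probability that it votes $\nu$.
\end{proof}

We can now remove the adaptivity.

\begin{proof}[Proof of Lemma~\ref{lem:dom}]
Fix a transcript $\tau$ that has positive probability in the real game. Let $\tau_i$ be the votes of the $i$-th counter in $\tau$; they are monotone.

The game produces $\tau$ if and only if, for every $i$, counter $i$ votes $\tau_i$ on the fixed run determined by $\tau$. This follows by induction on the polls: as long as all votes agree with $\tau$, the game follows that run. The equivalence holds in the real game and in the model game.

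Let $B_i$ be the set of keys with which counter $i$ votes $\tau_i$ on this run, and let $\mu_i$ be its density. The sets $B_i$ depend on $\tau$ but not on the seed of the bank. By Lemma~\ref{lem:walk}, Lemma~\ref{lem:one} and the independence of the model counters,
\[
\Pr_{\mathrm{real}}(\tau)\le\prod_{i=1}^{r\kappa}(\mu_i+\gamma)
\le Z^{r\kappa}\prod_{i=1}^{r\kappa}\Pr(\text{model counter $i$ votes $\tau_i$ on this run})
=Z^{r\kappa}\Pr_{\mathrm{model}}(\tau).
\]
Finally $Z\le e^{65/k}$, so $Z^\kappa\le e^{65(\log k)/k}\le2$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
We use the inner product given by the uniform distribution on the vertices. Let $A$ be the transition matrix of the graph, let $\Pi$ be the projection onto the constant functions, and let $\Pi_i$ be multiplication by the indicator of $B_i$. The operator $A-(1-\lambda)\Pi$ has norm at most $\lambda$. Put $\nu_i=(1-\lambda)\mu_i+\lambda$, so that $\nu_i\ge\mu_i$. By the Cauchy--Schwarz inequality,
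\[
\|\Pi_iA\Pi_{i+1}\|\le(1-\lambda)\sqrt{\mu_i\mu_{i+1}}+\lambda\le\sqrt{\nu_i\nu_{i+1}} .
\]
The probability in question equals
\[
\bigl\langle\Pi_1\mathbf 1,\ (\Pi_1A\Pi_2)\cdots(\Pi_{t-1}A\Pi_t)\,\Pi_t\mathbf 1\bigr\rangle
\le\sqrt{\mu_1\mu_t}\prod_{i<t}\sqrt{\nu_i\nu_{i+1}}\le\prod_{i\le t}\nu_i .\qedhere
\]
\end{proof}

\end{document}
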